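\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bff}{\mathbb{F}}
\newcommand{\fix}{\operatorname{Fix}}
\newcommand{\inte}{\operatorname{int}}
\renewcommand{\hom}{\operatorname{Hom}}

\title{Periodic maps of five-space without fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $m$ is divisible by three distinct primes, then $\br^5$ admits a
diffeomorphism of period $m$ with no fixed point. This decides P.~A.~Smith's
fixed-point question for Euclidean spaces in the two remaining dimensions,
five and six.

Together with work of Smith, Kister, and Haynes, Kwasik, Mast and Schultz,
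the construction determines every period and dimension in which a smooth
example exists. The proof uses general position and Borel equivariant
cohomology.
\end{abstract}

\maketitle

\section{Introduction}

A finite group of Euclidean motions fixes the center of mass of each of its
orbits. For a periodic homeomorphism of $\br^n$ no such averaging is
available. Nevertheless, Smith~\cite{Smith41} proved that a fixed point exists
whenever the period is a prime power, and he asked whether this hypothesis
could be dropped. The answer is known to be yes for $n\le 4$ and no for
$n\ge 7$. We show here that it is no in the two dimensions between. Write
$\omega(m)$ for the number of distinct primes dividing $m$.

\begin{thm*}[\ref{maintheorem}]
Let $m>1$ be an integer.
\begin{enumerate}
\item If $\omega(m)\ge 3$, then some rotation of $S^5$ of order $m$ has no
fixed point and leaves invariant an open set diffeomorphic to $\br^5$.
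\item There is a fixed-point-free diffeomorphism of $\br^n$ of period $m$ if
and only if either $n\in\{5,6\}$ and $\omega(m)\ge 3$, or $n\ge 7$ and
$\omega(m)\ge 2$.
\end{enumerate}
\end{thm*}

The smallest example has period $30$. It is the restriction of
$$(z_1,z_2,z_3)\mapsto(-z_1,\ e^{2\pi i/3}z_2,\ e^{2\pi i/5}z_3)$$
to an open subset of the unit sphere in $\bc^3$.

Our main tool is the one with which McCooey~\cite{McCooey} studied
homologically trivial actions on four-manifolds. Above the dimension of a
space, its Borel equivariant cohomology agrees with that of its singular set,
and when the singular set has small dimension one can compute there. McCooey
uses this comparison to exclude actions. We use it to show that an obstruction
to constructing one vanishes.

Our copy of $\br^5$ is the complement of the intersection of a decreasing
sequence of invariant thickened $2$-complexes in $S^5$. Each must be placed
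inside its predecessor so that the inclusion is zero on second homology. The
obstruction to doing so is an equivariant class of degree two on the singular
set of the complex. That singular set is a graph, so the class can be computed
on fixed-point sets, one factor of the group at a time. With three factors, the
fixed-point set of each one contains points fixed by either of the others, and
this gives enough freedom to make the class vanish.

The first negative answers to Smith's question came from Conner and
Floyd~\cite{ConnerFloyd}, who constructed periodic maps without fixed points on
contractible manifolds. Kister~\cite{Kister61, Kister63} obtained examples on
Euclidean spaces, and then smooth examples on $\br^8$ of every period that is
not a prime power. Haynes, Kwasik, Mast and Schultz~\cite{HKMS} lowered the
dimension to seven. In the positive direction, Smith~\cite{Smith60} showed that
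a fixed point exists if $n\le 4$, and also if $n\le 6$ and the map is a
diffeomorphism whose period is a product of two primes. Our theorem shows that
the condition on the period in this last result is essential. For non-cyclic
groups, Morimoto's action of $A_5$ on $S^6$ with one fixed
point~\cite{Morimoto} gives an action on $\br^6$ with none. We know of no
earlier smooth action of any finite group on $\br^5$ without a fixed point.

The new content of the theorem is thus the existence of examples in dimensions
five and six. One refinement of the question is not decided here: whether
$\br^5$ or $\br^6$ has a fixed-point-free \emph{non-smooth} homeomorphism of
period $m$ with $\omega(m)=2$.

\subsection{Structure of the paper}

Section~\ref{examples} recalls the facts we need from Smith theory and
describes the linear action in which the construction takes place.
Section~\ref{borel} contains the calculation in equivariant cohomology. The
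argument then divides according to the number of primes.
Section~\ref{two} excludes two primes in dimensions at most six, and
Section~\ref{three} carries out the inductive step for three or more. The main
theorem and two corollaries are proved in Section~\ref{proofs}.

\subsection{Acknowledgments}

Several ideas used below are due to others. The comparison with the singular
set goes back to Borel~\cite{Borel}, and reached~\cite{McCooey} through the
work of Edmonds~\cite{Edmonds}. Passing to a limit along inessential
equivariant maps is the device of Conner and Floyd. Realizing such maps by
embeddings in general position is the approach of~\cite{Kister63}
and~\cite{HKMS}. Building the singular set first, and then correcting the
homology with free cells, is familiar from Oliver's work~\cite{Oliver}.

\section{Preliminaries and a linear example}\label{examples}

The period of a map is its exact order. Homology has integer coefficients
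unless others are shown. We use the following form of Smith's theorems
(see~\cite{Borel} and~\cite[Chapter III]{Bredon}).

\begin{thm}\label{smith}
Let a nontrivial finite $p$-group $P$ act effectively on $\br^n$. Then
$\fix(P)$ is a nonempty, $\bff_p$-acyclic, orientable $\bff_p$-cohomology
manifold of dimension less than $n$. If $p$ is odd, its codimension is even.
\end{thm}

This accounts for the low-dimensional cases, by an argument of Smith.

\begin{prop}\label{lowdim}
Let $g$ be a periodic homeomorphism of $\br^n$. Suppose that for some odd
prime $p$, the Sylow $p$-subgroup $P$ of $\langle g\rangle$ is nontrivial and
$\dim\fix(P)\le 2$. Then $g$ has a fixed point. In particular, every periodic
homeomorphism of $\br^n$ has a fixed point when $n\le 4$.
\end{prop}

\begin{proof}
A second countable cohomology manifold of dimension at most two is a
manifold~\cite[V.16]{Sheaf}. Being orientable and $\bff_p$-acyclic, $\fix(P)$
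is therefore a point, a line, or a plane. It is invariant under $g$, and a
periodic map of any of these spaces has a fixed point (for the plane,
see~\cite{ConstantinKolev}).

Now let $n\le 4$. If the period is a power of two, Theorem~\ref{smith} applies
directly. Otherwise some odd $p$ divides the period, and
$\dim\fix(P)\le n-2\le 2$.
\end{proof}

The next example fixes the notation for Sections~\ref{three} and~\ref{proofs}.

\begin{eg}\label{linear}
If $\omega(m)\ge 3$, write $m=m_1m_2m_3$ with the $m_i$ pairwise coprime and
greater than one. Let $G_i$ be the group of $m_i$-th roots of unity, acting on
the $i$-th coordinate of $S^5\subset\bc^3$. Then $G=G_1\times G_2\times G_3$ is
cyclic of order $m$, and it has no fixed point on $S^5$.

Every nontrivial element of $G_i$ has as its fixed-point set the $3$-sphere
$F_i=\{z_i=0\}$. The singular set of the action, that is, the set of points
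with nontrivial stabilizer, is
$$\Sigma=F_1\cup F_2\cup F_3.$$
For $\{i,j,k\}=\{1,2,3\}$, let $C_k$ be the circle $F_i\cap F_j$, and put
$C=C_1\cup C_2\cup C_3$. The group $G/G_i$ acts freely on $F_i\setminus C$.

The arguments of the three coordinates give a homotopy equivalence from
$S^5\setminus\Sigma$ to a $3$-torus. Thus
$\pi_1(S^5\setminus\Sigma)=\bz^3$, with a basis $\mu_1,\mu_2,\mu_3$ represented
by meridians of the $F_i$. Every neighborhood of a point of $C_k$ contains a
torus
$$T_k=\{|z_i|=|z_j|=\varepsilon,\ z_k=\text{constant}\},$$
whose class in $H_2(\bz^3)=\Lambda^2\bz^3$ is $\pm\mu_i\wedge\mu_j$.

We triangulate $S^5$ as a join of three polygons, so that $G$ acts simplicially
and the $F_i$ are subcomplexes. General position and regular neighborhoods
refer to this PL structure; see~\cite{RourkeSanderson}.
\end{eg}

\section{Equivariant cohomology and an extension criterion}\label{borel}

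Let $H$ be a finite group, $(X,Y)$ a pair of $H$-spaces, and $A$ a
$\bz H$-module. We write $H^*_H(X,Y;A)$ for the cohomology of
$(EH\times_HX,\,EH\times_HY)$ with local coefficients in $A$. There is a
spectral sequence
$$H^i(H;H^j(X,Y;A))\Rightarrow H^{i+j}_H(X,Y;A).$$
In particular, if $H_0(X,Y)=H_1(X,Y)=0$, there is a natural isomorphism
\begin{equation}\label{edge}
H^2_H(X,Y;A)\cong\hom_H(H_2(X,Y),A).
\end{equation}

We need the comparison with the singular set in the following form
(compare~\cite[Section 3]{McCooey}).

\begin{lem}\label{localize}
Let $(X,Y)$ be an $H$-CW pair such that $H$ acts freely on $X\setminus Y$ and
$\dim X\le d$. Let $x\in Y$ be a fixed vertex. Then the restriction
$H^k_H(X,x;A)\to H^k_H(Y,x;A)$ is an isomorphism for $k>d$.
\end{lem}

\begin{proof}
The cellular chain complex $C_*(X,Y)$ is free over $\bz H$, so $H^*_H(X,Y;A)$
is the cohomology of $\hom_H(C_*(X,Y),A)$. This vanishes above degree $d$. Now
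use the exact sequence of the triple $(X,Y,x)$.
\end{proof}

The next proposition is the cohomological step in our construction.

\begin{prop}\label{extension}
Let $U$ be a simply connected $H$-space with $U^H$ path-connected. Let
$R\subset U$ be a finite $H$-complex which deformation retracts equivariantly
onto a graph $\Gamma$. Assume that
\begin{enumerate}
\item $\Gamma^H$ is nonempty and connected, and $H$ acts freely on
$\Gamma\setminus\Gamma^H$;
\item the image of $H_1(\Gamma^H)\to H_1(U^H)$ lies in $|H|\cdot H_1(U^H)$.
\end{enumerate}
Let $Z$ be a simply connected complex obtained from $R$ by attaching free
orbits of $2$-cells, and let $\varphi:Z\to U$ be an equivariant map extending
the inclusion of $R$. Then $\varphi_*:H_2(Z)\to H_2(U)$ extends to an
$H$-homomorphism $H_2(Z,R)\to H_2(U)$.
\end{prop}

Here $H_2(Z)$ is a submodule of $H_2(Z,R)$, since $H_2(R)=0$.

\begin{proof}
Put $A=H_2(U)$ and choose a vertex $x\in\Gamma^H$. By~\eqref{edge}, the identity
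of $A$ defines a class $\iota\in H^2_H(U,x;A)$. The exact sequence of the triple
$(Z,R,x)$ becomes
$$\hom_H(H_2(Z,R),A)\to\hom_H(H_2(Z),A)\to H^2_H(R,x;A),$$
and $\varphi^*\iota$ is the element $\varphi_*$ of the middle group. So we must
show that $\iota$ restricts to zero on $R$, or equivalently on $\Gamma$. By
Lemma~\ref{localize} with $d=1$, it is enough to show that it restricts to zero
on $\Gamma^H$.

A loop $\gamma$ in $U^H$ based at $x$ is an equivariant map from a circle with
trivial action. It therefore gives a class
$$\gamma^*\iota\in H^2_H(S^1,*\,;A)\cong H^1(H;A).$$
This class depends only on the based homotopy class of $\gamma$ in $U^H$, and
the pinch map $S^1\to S^1\vee S^1$ shows that it is additive in $\gamma$. We
obtain a homomorphism $H_1(U^H)\to H^1(H;A)$. The target is annihilated by
$|H|$, so by (2) we have $\gamma^*\iota=0$ for every loop $\gamma$ in
$\Gamma^H$.

Finally, $\Gamma^H$ is homotopy equivalent to a wedge of circles, and $H$ acts
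trivially on it. Hence $H^2_H(\Gamma^H,x;A)$ is the direct sum of the
corresponding groups for those circles, and $\iota$ restricts to zero.
\end{proof}

\section{The case of two primes}\label{two}

For period $pq$ the following result is Smith's~\cite{Smith60}. We give a proof
which allows prime powers, and which shows where the number of primes matters.

\begin{prop}\label{twoprimes}
If $n\le 6$ and $\omega(m)=2$, then every diffeomorphism of $\br^n$ of period
$m$ has a fixed point.
\end{prop}

\begin{proof}
Write the group generated by the diffeomorphism as $P\times Q$, where $P$ is a
$p$-group with $p$ odd and $Q$ is a $q$-group. Put $F=\fix(P)$. By
Theorem~\ref{smith} and Proposition~\ref{lowdim}, we may assume that $F$ is a
connected, orientable submanifold of codimension two. The group $P$ acts
faithfully, by rotations, on its normal planes.

Consider the equivariant Thom class in $H^2_P(\br^n,\br^n\setminus F;\bz)$.
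Restricting to a point of $F$ shows that its image in
$H^2_P(\br^n;\bz)=H^2(P;\bz)$ is the Euler class of a faithful rotation
representation. This is a generator. By exactness, the map
$$H^2(P;\bz)\to H^2_P(\br^n\setminus F;\bz)$$
is zero.

If there is no fixed point, then $F'=\fix(Q)$ is a $P$-invariant subset of
$\br^n\setminus F$. Hence $H^2(P;\bz)\to H^2_P(F';\bz)$ is zero as well. But
$F'$ is $\bff_q$-acyclic, so it is connected and $H_1(F')=qH_1(F')$. It follows
that $H^1(F';\bz)=\hom(H_1(F'),\bz)=0$. No differential in the spectral sequence
for $F'$ can then reach $H^2(P;\bz)$, so this nonzero group injects into
$H^2_P(F';\bz)$. This is a contradiction.
\end{proof}

If $Q$ has order divisible by two different primes, Smith theory no longer makes
$\fix(Q)$ connected, and the argument fails. In the examples we now construct,
such fixed-point sets are disconnected unions of open arcs.

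\section{The case of three or more primes}\label{three}

We return to the action of Example~\ref{linear}. Call a $G$-invariant open set
$U\subset S^5$ \emph{ample} if
\begin{itemize}
\item[(a)] $U$ meets each circle $C_i$, and each $U\cap F_i$ is connected;
\item[(b)] $U\setminus\Sigma$ is connected, and
$\pi_1(U\setminus\Sigma)\to\pi_1(S^5\setminus\Sigma)=\bz^3$ is an isomorphism.
\end{itemize}
The sphere itself is ample. We will find, inside any ample set, a smaller one
whose inclusion is trivial on reduced homology.

The first lemma says that two-dimensional homology classes can be represented by
spheres which miss the singular set.

\begin{lem}\label{spherical}
If $U$ is ample, then $U$ is simply connected, and the composition
$$\pi_2(U\setminus\Sigma)\to H_2(U\setminus\Sigma)\to H_2(U)$$
is surjective.
\end{lem}

\begin{proof}
Since $\Sigma$ has codimension two, $U$ is connected and
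$\pi_1(U\setminus\Sigma)\to\pi_1(U)$ is onto. By (b), the first group is
generated by meridians of the $F_i$, and these bound disks in $U$. So $U$ is
simply connected.

Since $C$ has codimension four, $H_2(U\setminus C)\cong H_2(U)$. Each
$(U\cap F_i)\setminus C$ is connected, by (a) and because $C\cap F_i$ has
codimension two in $F_i$. The Thom isomorphism therefore gives
$H_2(U\setminus C,U\setminus\Sigma)\cong\bz^3$, with a basis of meridian disks.
By (b), the boundary map from this group to $H_1(U\setminus\Sigma)$ is an
isomorphism. Hence $H_2(U\setminus\Sigma)\to H_2(U)$ is onto.

Now consider Hopf's exact sequence
$$\pi_2(U\setminus\Sigma)\to H_2(U\setminus\Sigma)\to H_2(\bz^3)\to 0.$$
By (a), the tori $T_1,T_2,T_3$ of Example~\ref{linear} can be chosen inside
small balls contained in $U$. Their classes generate $H_2(\bz^3)$ and vanish in
$H_2(U)$. Given a class in $H_2(U)$, lift it to $H_2(U\setminus\Sigma)$ and
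subtract a combination of the $[T_k]$ to make its image in $H_2(\bz^3)$ zero.
The result is a spherical lift of the same class.
\end{proof}

Next we construct the singular set of the smaller complex. It is here that we
use the presence of three factors.

\begin{lem}\label{graph}
If $U$ is ample, there is a finite, connected, $G$-invariant graph
$\Gamma\subset U\cap\Sigma$ with the following properties. It meets each $C_i$.
Each $\Gamma_i=\Gamma\cap F_i$ is connected, and the image of
$H_1(\Gamma_i)\to H_1(U\cap F_i)$ lies in $m_i\cdot H_1(U\cap F_i)$.
\end{lem}

\begin{proof}
Choose points $x_i\in U\cap C_i$. We construct $\Gamma_1$; the other two graphs
are obtained by permuting the indices.

For $j=2,3$, let $g_j$ generate $G_j$, and let $\nu_j\in\bz G_j$ be the sum of
the elements of $G_j$. Put
$$e=(1-g_2)(1-g_3).$$
The points $x_2$ and $x_3$ lie in $U\cap F_1$, and they satisfy $g_3x_2=x_2$ and
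$g_2x_3=x_3$. So for any path $\alpha$ in $U\cap F_1$ from $x_2$ to $x_3$, the
chain $e\alpha$ is a cycle. Fix such a path, and let $w\in H_1(U\cap F_1)$ be
the class of $e\alpha$.

The element $m_j-\nu_j$ has augmentation zero, so it equals $(1-g_j)s_j$ for
some $s_j\in\bz G_j$. Since $\nu_je=0$, we have $\nu_jw=0$, and therefore
$$e\,s_2s_3\,w=(m_2-\nu_2)(m_3-\nu_3)\,w=m_2m_3\,w.$$
As $m_1$ is prime to $m_2m_3$, we may choose an integer $t$ such that
$$k=1+t\,m_2m_3$$
is divisible by $m_1$. Let $\beta$ be a loop in $U\cap F_1$, based at $x_2$,
which represents $t\,s_2s_3\,w$. Let $\alpha'$ be $\beta$ followed by $\alpha$.
Then
\begin{equation}\label{multiplier}
[e\alpha']=w+t\,e\,s_2s_3\,w=k\,w.
\end{equation}

By general position in dimension three, a homotopy relative to the endpoints
makes $\alpha'$ a PL arc whose interior misses $C$ and embeds in the
$3$-manifold $(F_1\setminus C)/G$. Let $\Gamma_1$ be the union of the translates
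of this arc. It is the complete bipartite graph on the two orbits $G_2x_2$ and
$G_3x_3$, and its edges are permuted simply transitively by $G_2\times G_3$.
Hence $H_1(\Gamma_1)$ is the kernel of
$$\bz[G_2\times G_3]\to\bz G_2\oplus\bz G_3.$$
This kernel is the tensor product of the two augmentation ideals. It has rank
$(m_2-1)(m_3-1)$ and is generated as a module by $e$. By~\eqref{multiplier}, the
image of $H_1(\Gamma_1)$ lies in $k\cdot H_1(U\cap F_1)$.

Put $\Gamma=\Gamma_1\cup\Gamma_2\cup\Gamma_3$. Two of these graphs meet exactly
in the orbit of vertices on their common circle. So $\Gamma$ is connected and
$\Gamma\cap F_i=\Gamma_i$.
\end{proof}

It remains to add the free cells.

\begin{prop}\label{step}
Let $U$ be ample, and let $\Gamma$ be as in Lemma~\ref{graph}. There is a
compact, $G$-invariant, five-dimensional submanifold $N\subset U$ such that
\begin{enumerate}
\item $N$ is obtained from a regular neighborhood of $\Gamma$ by attaching
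$2$-handles disjoint from $\Sigma$;
\item $\inte N$ is ample;
\item $H_2(N)\to H_2(U)$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R\subset U$ be the second derived neighborhood of $\Gamma$ in a fine
invariant subdivision having $\Gamma$ as a subcomplex. Then $R$ deformation
retracts equivariantly onto $\Gamma$, and $R\cap F_i$ is a regular neighborhood
of $\Gamma_i$ in $F_i$. The standard deformation of $R\setminus\Gamma$ onto
$\partial R$ moves each point within its open simplex, so it preserves the
complement of $\Sigma$. Since $\Gamma\subset\Sigma$, it follows that
$R\setminus\Sigma$ deformation retracts onto $\partial R\setminus\Sigma$, and
that $U\setminus\Sigma$ deformation retracts onto
$$E=U\setminus(\Sigma\cup\inte R).$$
The space $E$ is a $5$-manifold with boundary $\partial R\setminus\Sigma$, and
$G$ acts freely on it.

\smallskip
\noindent\emph{Attaching the handles.}
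The space $R\setminus\Sigma$ is connected and has the homotopy type of a finite
complex. It contains a meridian of each $F_i$, so
$\pi_1(R\setminus\Sigma)\to\bz^3$ is onto. As $\bz^3$ is finitely presented, the
kernel is the normal closure of finitely many loops
$\lambda_1,\dots,\lambda_l$. We may take these in the $4$-manifold
$\partial R\setminus\Sigma$. By general position in its quotient by $G$, we may
also assume that the loops and all their translates are disjoint embedded
circles.

By (b), each $\lambda_j$ is null-homotopic in $U\setminus\Sigma$, and hence
extends to a map $D_j:D^2\to E$. Let $Z$ be the complex obtained from $R$ by
attaching one free orbit of $2$-cells along the translates of each $\lambda_j$.
The maps $D_j$ define an equivariant map $\varphi:Z\to U$. Note that $Z$ does
not depend on the choice of the $D_j$.

By general position in the $5$-manifold $E/G$, a homotopy relative to the
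boundary makes the $D_j$ and all their translates into disjoint, properly
embedded disks in $E$. Let $N$ be the union of $R$ with an invariant regular
neighborhood of these disks in $E$. Then (1) holds, and $N\simeq Z$, with the
inclusion $N\subset U$ corresponding to $\varphi$.

We have $N\cap F_i=R\cap F_i$, so $\inte N$ satisfies (a). Up to homotopy,
$N\setminus\Sigma$ is obtained from $R\setminus\Sigma$ by attaching $2$-cells
along the translates of the $\lambda_j$. These translates lie in the kernel of
$\pi_1(R\setminus\Sigma)\to\bz^3$ and normally generate it, so $\inte N$
satisfies (b). Thus (1) and (2) hold for \emph{every} choice of the $D_j$. By
Lemma~\ref{spherical}, $Z$ is simply connected.

\smallskip
\noindent\emph{Correcting the disks.}
For each $i$ we have $U^{G_i}=U\cap F_i$ and $\Gamma^{G_i}=\Gamma_i$, and $G_i$
acts freely on $\Gamma\setminus\Gamma_i$. By Lemmas~\ref{spherical}
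and~\ref{graph}, Proposition~\ref{extension} applies with $H=G_i$. It gives a
$G_i$-homomorphism
$$\psi_i:H_2(Z,R)\to H_2(U)$$
extending $\varphi_*$. The sum $\sum_{g\in G/G_i}g\psi_ig^{-1}$ is a
$G$-homomorphism extending $(m/m_i)\varphi_*$. The three integers $m/m_i$ have
greatest common divisor one. So an integral combination of these three sums is a
$G$-homomorphism $\psi:H_2(Z,R)\to H_2(U)$ extending $\varphi_*$.

The module $H_2(Z,R)$ is free over $\bz G$, with a basis $d_1,\dots,d_l$ given
by the cells attached along $\lambda_1,\dots,\lambda_l$. By
Lemma~\ref{spherical}, there is a class
$\sigma_j\in\pi_2(E)\cong\pi_2(U\setminus\Sigma)$ whose image in $H_2(U)$ is
$-\psi(d_j)$. Replace $D_j$ by its connected sum with $\sigma_j$, and extend
equivariantly. This does not change the boundary loops. The new map $Z\to U$
induces $\varphi_*-\psi|_{H_2(Z)}=0$ on $H_2(Z)$. The manifold $N$ built from
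the new disks therefore satisfies (3) as well.
\end{proof}

\section{Proofs of the main results}\label{proofs}

We shall use two published results. The first is Stallings's
characterization of Euclidean space~\cite{Stallings}: a contractible smooth
manifold without boundary, of dimension $n\ge 5$, which is simply connected at
infinity is diffeomorphic to $\br^n$. The second is the theorem of Haynes,
Kwasik, Mast and Schultz~\cite{HKMS}: if $\omega(m)\ge 2$, then $\br^7$ has a
fixed-point-free diffeomorphism of period $m$. The latter is needed only for the
case $n\ge 7$, $\omega(m)=2$ of part (2).

\begin{thm}\label{maintheorem}
Let $m>1$ be an integer.
\begin{enumerate}
\item If $\omega(m)\ge 3$, then some rotation of $S^5$ of order $m$ has no
fixed point and leaves invariant an open set diffeomorphic to $\br^5$.
\item There is a fixed-point-free diffeomorphism of $\br^n$ of period $m$ if
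and only if either $n\in\{5,6\}$ and $\omega(m)\ge 3$, or $n\ge 7$ and
$\omega(m)\ge 2$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The rotation is a generator of the group $G$ of Example~\ref{linear}. Put
$U_0=S^5$. Given the ample set $U_{j-1}$, choose $N_j\subset U_{j-1}$ by
Proposition~\ref{step}, and put $U_j=\inte N_j$. Define
$$K=\bigcap_{j\ge 1}N_j,\qquad M=S^5\setminus K.$$
Then $K$ is compact and nonempty, and $M$ is a nonempty invariant open set. We
check that $M$ satisfies the hypotheses of Stallings's theorem.

Each $N_j$ has the homotopy type of a finite, simply connected $2$-complex. Its
reduced homology is therefore free and concentrated in degree two. The inclusion
$N_{j+1}\subset N_j$ is zero on $H_2$, so it is zero on reduced cohomology. By
continuity, $K$ has the \v{C}ech cohomology of a point. By Alexander duality,
$M$ is acyclic.

Let $O$ be a connected open set containing $N_j$. Up to homotopy,
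$O\setminus N_j$ is obtained from $O$ by deleting first a graph and then
finitely many properly embedded $2$-disks. These have codimension at least
three. So $O\setminus N_j$ is connected, and
$\pi_1(O\setminus N_j)\cong\pi_1(O)$.

Apply this with $O=U_i$ and $j>i$. Since $U_i$ is simply connected, so is the
increasing union
$$U_i\setminus K=\bigcup_{j>i}\,(U_i\setminus N_j).$$
For $i=0$, this says that $M$ is simply connected, and hence contractible. For
$i\ge 1$, the set $U_i\setminus K$ is the complement in $M$ of the compact set
$S^5\setminus U_i$, and these compact sets exhaust $M$. Thus $M$ is simply
connected at infinity, and it is diffeomorphic to $\br^5$.

(2) A nontrivial rotation cannot be the identity on a nonempty open set. So the
rotation in (1) restricts to a fixed-point-free diffeomorphism of
$M\cong\br^5$ of period exactly $m$. Taking products with identity maps gives
examples for all $n\ge 5$ when $\omega(m)\ge 3$. When $\omega(m)=2$, the
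examples of~\cite{HKMS} likewise cover all $n\ge 7$.

In every other case a fixed point exists. This follows from
Theorem~\ref{smith} if $\omega(m)=1$, from Proposition~\ref{lowdim} if
$n\le 4$, and from Proposition~\ref{twoprimes} if $n\le 6$ and $\omega(m)=2$.
\end{proof}

Combining the theorem with Proposition~\ref{lowdim} answers Smith's question in
every dimension.

\begin{cor}
Every periodic homeomorphism of $\br^n$ has a fixed point if and only if
$n\le 4$. The same holds for periodic diffeomorphisms. \qed
\end{cor}

The fixed-point sets of the subgroups $G_i$ in our examples can be described
quite precisely. Their homology is not finitely generated, and it distinguishes
many of the examples from one another.

\begin{cor}
If $\omega(m)\ge 3$, there are uncountably many fixed-point-free diffeomorphisms
of $\br^5$ of period $m$, no two of which are conjugate by a homeomorphism.
\end{cor}

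\begin{proof}
Let $\Pi$ be any set of primes which contains those dividing $m_1$ and none of
those dividing $m_2m_3$. Some power of any integer prime to $m_2m_3$ is
congruent to $1$ modulo $m_2m_3$. So we can choose positive integers
$k_2,k_3,\dots$, each a product of primes in $\Pi$, such that $m_1$ divides
$k_j$, $k_j\equiv 1\pmod{m_2m_3}$, and every prime in $\Pi$ divides infinitely
many $k_j$.

Carry out the construction with the same points $x_1,x_2,x_3$ at every stage.
At stage $j\ge 2$, in forming the graph $\Gamma_1$ of Lemma~\ref{graph}, take
$\alpha$ to be the arc $\alpha'$ of the previous stage, and take $k=k_j$. Each
$N_j\cap F_1$ deformation retracts onto the graph $\Gamma_1$ of stage $j$. Its
first homology is thus identified with
$\bz[G_2\times G_3]\,e\cong\bz^{\rho}$, where $\rho=(m_2-1)(m_3-1)$.
By~\eqref{multiplier}, the inclusion $N_j\cap F_1\subset N_{j-1}\cap F_1$
induces multiplication by $k_j$.

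Alexander duality in the $3$-sphere $F_1$ now gives
$$H_1(M^{G_1})\cong\check H^1(K\cap F_1)\cong
\bz[\,1/p : p\in\Pi\,]^{\rho}.$$
This group determines $\Pi$. It is a conjugacy invariant, because $G_1$ is the
only subgroup of $G$ of order $m_1$. There are uncountably many choices of
$\Pi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Borel} A.~Borel et al., \emph{Seminar on Transformation Groups},
Ann. of Math. Studies 46, Princeton University Press, 1960.

\bibitem{Bredon} G.~E. Bredon, \emph{Introduction to Compact Transformation
Groups}, Academic Press, 1972.

\bibitem{Sheaf} G.~E. Bredon, \emph{Sheaf Theory}, second edition, Graduate
Texts in Mathematics 170, Springer, 1997.

\bibitem{ConnerFloyd} P.~E. Conner and E.~E. Floyd, On the construction of
periodic maps without fixed points, \emph{Proc. Amer. Math. Soc.} 10 (1959),
354--360.

\bibitem{ConstantinKolev} A.~Constantin and B.~Kolev, The theorem of
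Ker\'ekj\'art\'o on periodic homeomorphisms of the disc and the sphere,
\emph{Enseign. Math.} 40 (1994), 193--204.

\bibitem{Edmonds} A.~L. Edmonds, Aspects of group actions on four-manifolds,
\emph{Topology Appl.} 31 (1989), 109--124.

\bibitem{HKMS} R.~Haynes, S.~Kwasik, J.~Mast and R.~Schultz, Periodic maps on
$\br^7$ without fixed points, \emph{Math. Proc. Cambridge Philos. Soc.} 132
(2002), 131--136.

\bibitem{Kister61} J.~M. Kister, Examples of periodic maps on Euclidean spaces
without fixed points, \emph{Bull. Amer. Math. Soc.} 67 (1961), 471--474.

\bibitem{Kister63} J.~M. Kister, Differentiable periodic actions on $E^8$
without fixed points, \emph{Amer. J. Math.} 85 (1963), 316--319.

\bibitem{McCooey} M.~P. McCooey, Symmetry groups of four-manifolds,
\emph{Topology} 41 (2002), 835--851.

\bibitem{Morimoto} M.~Morimoto, On one fixed point actions on spheres,
\emph{Proc. Japan Acad. Ser. A} 63 (1987), 95--97.

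\bibitem{Oliver} R.~Oliver, Fixed-point sets of group actions on finite acyclic
complexes, \emph{Comment. Math. Helv.} 50 (1975), 155--177.

\bibitem{RourkeSanderson} C.~P. Rourke and B.~J. Sanderson, \emph{Introduction
to Piecewise-Linear Topology}, Springer, 1972.

\bibitem{Smith41} P.~A. Smith, Fixed-point theorems for periodic
transformations, \emph{Amer. J. Math.} 63 (1941), 1--8.

\bibitem{Smith60} P.~A. Smith, New results and old problems in finite
transformation groups, \emph{Bull. Amer. Math. Soc.} 66 (1960), 401--415.

\bibitem{Stallings} J.~Stallings, The piecewise-linear structure of Euclidean
space, \emph{Proc. Cambridge Philos. Soc.} 58 (1962), 481--488.

\end{thebibliography}

\end{document}
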